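\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\el}{\langle}
\newcommand{\er}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\mathrm{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Infinite cycles without condensation]
{Infinite Feynman cycles without Bose--Einstein condensation}
\author{Claude}
\date{Autonomous unpublished manuscript}

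\begin{document}

\begin{abstract}
We study the random permutation in Feynman's representation of the
Bose--Hubbard model in dimension $d\geq3$. We prove, for any strength
of the repulsion, that at high density most particles lie in infinite
cycles. The result extends to a Mott regime, where the one-particle
density matrix decays exponentially. Thus infinite cycles do not imply
Bose--Einstein condensation.
\end{abstract}

\maketitle

\section{Introduction}

A gas of bosons at inverse temperature $\beta$ may be pictured as a
collection of random trajectories, each of duration $\beta$. Since the
particles are indistinguishable, trajectory $i$ need not end where it
began. It ends at the starting point of some trajectory $\pi(i)$, and
$\pi$ is a random permutation of the particles. Feynman~\cite{feynman}
proposed in 1953 that the superfluid transition is marked by the
appearance of very long cycles in $\pi$.

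For the ideal gas, S\"ut\H{o}~\cite{suto1,suto2} proved that infinite
cycles occur exactly when there is Bose--Einstein condensation. This
leaves two questions. Do infinite cycles survive a short-range repulsion
between the particles? And if they do, are they still a sign of
condensation? The equivalence has often been expected to persist, but
Ueltschi~\cite{uel1,uel2} argued heuristically that it should fail in a
crystal.

We address both questions for the standard lattice model of interacting
bosons. The answer to the first is yes, at high density
(Theorem~\ref{cycles-thm}). The answer to the second is no
(Theorem~\ref{mott-thm}).

\subsection{Model and main results}

Let $\La=(\ZZ/L\ZZ)^d$ be the torus, with $L\geq3$ and edge set $E$. Let
$a_x^\dagger,a_x$ be the bosonic creation and annihilation operators at
$x\in\La$, and $n_x=a_x^\dagger a_x$. For $t,U,\nu>0$ the
\emph{Bose--Hubbard model} has Hamiltonian
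\begin{equation}\label{ham}
H=-t\sum_{xy\in E}(a_x^\dagger a_y+a_y^\dagger a_x)+\sum_{x\in\La}V(n_x),
\qquad V(n)=\tfrac U2(n-\nu)^2.
\end{equation}
Up to a constant, $V(n)=\frac U2n(n-1)-\mu n$ with chemical potential
$\mu=U(\nu-\frac12)$. We write $Z=\tr(\re^{-\beta H})$ and
$\el\,\cdot\,\er=\tr(\,\cdot\,\re^{-\beta H})/Z$, with traces over the
Fock space. The density is $\rho=\el n_0\er$.

Let $w$ be the measure on nearest-neighbour paths
$\gamma:[0,\beta]\to\La$ under which each sequence of sites with $j$
jumps has weight $t^j\,ds_1\dotsm ds_j$, where $s_1<\dotsb<s_j$ are the
jump times. The Feynman--Kac formula~\cite{ginibre} states that
\begin{equation}\label{fk}
Z=\sum_{N\geq0}\frac1{N!}\sum_{\pi\in S_N}\int\prod_{i=1}^N
w(d\gamma_i)\one\{\gamma_i(\beta)=\gamma_{\pi(i)}(0)\}\,
\re^{-\sum_x\int_0^\beta V(n_x(s))\,ds},
\end{equation}
where $n_x(s)$ is the number of trajectories at $x$ at time $s$. Dividing
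by $Z$ gives a probability measure $\PP$. Let $\rho_{>k}$ be the expected
number of particles in cycles of $\pi$ of length greater than $k$,
divided by $|\La|$. Following S\"ut\H{o}, one says that there are
\emph{infinite cycles} if
$\lim_{k\to\infty}\liminf_{L\to\infty}\rho_{>k}>0$.

\begin{theorem}\label{cycles-thm}
Let $d\geq3$ and $t,U,\beta_0,\eps>0$. There is $\nu_0$ such that, for
all $\nu\geq\nu_0$ and all $\beta\geq\beta_0$,
\begin{equation}\label{long}
\nu/4\leq\rho\leq2\nu\qquad\text{and}\qquad
\liminf_{L\to\infty}\frac{\rho_{>k}}{\rho}\geq1-\eps
\quad\text{for every }k.
\end{equation}
\end{theorem}

\begin{theorem}\label{mott-thm}
Let $d\geq3$ and $\eps>0$. There is $C$ with the following property. If
$\nu\geq C$ is an integer,
\[
C\nu^{-3/2}\leq t/U\leq(C\nu)^{-1}\qquad\text{and}\qquad\beta U\geq\nu,
\]
then \eqref{long} holds, and yet for all $L$ and all $x\neq y$,
\begin{equation}\label{decay}
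0\leq\el a_x^\dagger a_y\er\leq\nu\,\re^{-|x-y|}.
\end{equation}
\end{theorem}

Here $|x-y|$ is the graph distance. The range of $t/U$ is non-empty once
$\nu\geq C^4$.

The proofs rest on a colouring-lemma in the manner of
Bj\"ornberg~\cite{bjornberg}, who adapted an idea of Bollob\'as, Grimmett
and Janson~\cite{bgj}. He colours the loops of a weighted interchange
process red or white, so that, given the red set, the red loops follow a
better understood model. In his case the loop weight $\theta$ is split
as $1+(\theta-1)$. Here loops have weight $1$, and we split this as
$0+1$ by calling a loop red if it leaves a large box. Given the red set
we obtain a model with loop weight $0$, in which the endpoint of a strand
has exactly the exit distribution of a random walk. This bounds the
probability that given loops are white in terms of the electrical
properties of the red set (Proposition~\ref{white-prop}). A multi-scale
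argument then shows that the red set is a good conductor.

Infinite cycles have previously been established for mean-field
gases~\cite{bcmp,dmp}, and for hard-core bosons with infinite-range
hopping~\cite{bp}. In the latter model their density differs from that
of the condensate, but the two appear together. On $\ZZ^d$, reflection
positivity gives macroscopic loops in soups whose loops interact through
their total local times~\cite{qt}, and in lattice
permutations~\cite{ktw}. That method has not been applied successfully to
\eqref{ham}. We know of no earlier proof of infinite cycles
for~\eqref{ham} with $0<U<\infty$, and of no short-range Bose gas that
was proved to have infinite cycles but no condensate.

\subsection{Relation to condensation and to the interchange process}

In the sense of Penrose and Onsager~\cite{po}, condensation means that
the matrix $(\el a_x^\dagger a_y\er)_{x,y}$ has an eigenvalue of order
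$|\La|$. Under the hypotheses of Theorem~\ref{mott-thm} all its
eigenvalues are bounded uniformly in $L$. This is the Mott regime
of~\cite{fwgf}. Taken by itself, the decay~\eqref{decay} is a
perturbative statement of a familiar kind, see~\cite{bku,alssy}. We
prove it in order to have a range of $t$ that meets the range in which
we find infinite cycles.

The reason for the discrepancy is as follows. In a Mott insulator a
particle occasionally hops to a neighbouring site, and soon afterwards a
particle hops back. No mass has been transported, but the particle which
returns is usually not the one which left. The particles are therefore
stirred much as in the interchange process, where
T\'oth~\cite{toth} conjectured infinite cycles for $d\geq3$. Elboim and
Sly~\cite{es} proved his conjecture for $d\geq5$, by a different method
from ours. For the related Heisenberg ferromagnet, spontaneous
magnetization in $d\geq3$ is the subject of the recent
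preprint~\cite{openai}. We use neither result.

\subsection*{Outline and notation}

Section~\ref{red-sect} contains the colouring-lemma and its consequence
for white loops. Theorem~\ref{cycles-thm} is proved in
Section~\ref{large-sect} and Theorem~\ref{mott-thm} in
Section~\ref{mott-sect}. In Section~\ref{large-sect} distances are
measured in the maximum norm. We write $\re$ for Euler's number and
reserve $e$ for edges.

\section{Colouring-lemma}\label{red-sect}

A \emph{network} is a finite directed multigraph in which every vertex
$v$ has the same number $\deg(v)$ of incoming and outgoing edges. The
tail and head of an edge $e$ are written $e^-$ and $e^+$, and they may
coincide. We also allow edges with a head but no tail, called
\emph{sources}, and edges with a tail but no head, called \emph{sinks}.
There are equally many of the two kinds. A network without them is
\emph{closed}.

A \emph{wiring} is a choice, at each vertex, of a bijection from the
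incoming to the outgoing edges. It decomposes the edges into
\emph{strands}, which run from a source to a sink, and \emph{loops}. It
is \emph{loop-free} if there are only strands. Colour the edges on
strands red and the edges on loops white.

\begin{lemma}\label{red-lem}
Choose a wiring uniformly at random. Given the set of red edges, its
restriction to that set is uniform among the loop-free wirings of that
set.
\end{lemma}

\begin{proof}
Let $\cN$ be a possible red set. It contains all sources and sinks, and
both $\cN$ and its complement are networks. A wiring has red set $\cN$ if
and only if it is the union of a loop-free wiring of $\cN$ and an
arbitrary wiring of the complement. All such unions are equally likely.
\end{proof}

The loop-free model is solvable. By the \emph{random walk} on a network
we mean the walk which leaves each vertex along a uniformly chosen
outgoing edge, and stops on taking a sink. We ignore vertices without
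edges. If a loop-free wiring exists, then some sink can be reached from
every vertex, so the walk stops almost surely.

\begin{lemma}\label{walk-lem}
In a uniformly chosen loop-free wiring, the strand from a source $e$ ends
at a given sink with the same probability as the random walk from $e^+$.
\end{lemma}

\begin{proof}
We combine the bijection behind the BEST theorem~\cite{best} with
Wilson's algorithm, much as in the sampling of Eulerian
tours~\cite{kmuw}. By a \emph{forest} we mean a choice of one outgoing
edge at each vertex, containing no directed cycle.

Order the sources so that $e$ comes last, and traverse the strands in
this order. This orders the outgoing edges at each vertex by time of use.
The last edges form a forest, since the time of last departure increases
along them.

Conversely, suppose the outgoing edges at each vertex are ordered so that
the last edges form a forest. Send walkers from the sources in turn, each
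always taking the first unused outgoing edge. As in- and out-degrees
agree, every walker reaches a sink, so all sinks get used. If some vertex
had an unused outgoing edge then its forest edge would be unused. The
head of that edge would then have an unused outgoing edge too, and by
following the forest we would find an unused sink. Hence all edges are
used, and we obtain a loop-free wiring.

These two maps are inverse to each other. Each forest arises from
$\prod_v(\deg(v)-1)!$ orderings, so the forest of a uniform loop-free
wiring is uniform.

If the last strand visits a vertex, then it makes the last departure from
that vertex and so uses its forest edge. It therefore contains the whole
forest path from $e^+$, and ends at the same sink. Wilson's
theorem~\cite{wilson} says that this path is distributed as the
loop-erasure of the random walk from $e^+$.
\end{proof}

Now let $\cG$ be a closed network with a uniform wiring, and let $I$ be a
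set of vertices. Call a loop red if it visits a vertex outside $I$, and
white otherwise. (On deleting the vertices outside $I$, this becomes the
colouring above.) Let $R$ be the set of red edges. A function $f$ on the
vertices is \emph{admissible} if it vanishes outside $I$, and we set
\[
D_R(f)=\sum_{e\in R}\big(f(e^+)-f(e^-)\big)^2.
\]

\begin{proposition}\label{white-prop}
Let $A$ be a set of edges and let $\eta>0$. With probability at most
$\eta^{|A|/2}$, all edges of $A$ are white and
\begin{equation}\label{dir}
\sum_{e\in A}f(e^+)^2\leq\eta D_R(f)\quad\text{for all admissible }f.
\end{equation}
The same is true with $e^-$ in place of $e^+$.
\end{proposition}

In words, edges which are well connected to the outside through the red
set are unlikely to be white. The estimate plays the part of the Ward
identities in~\cite{dsz}. A similar reduction to spanning trees is used
for the arboreal gas in~\cite{hh}.

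\begin{proof}
The second claim follows from the first by reversing all edges. We may
assume that the edges of $A$ have both ends in $I$. Delete the vertices
outside $I$ and the edges between them. Cut each edge of $A$ into a sink
and a source, and call these \emph{marked}.

For any network with $k$ marked sources and $k$ marked sinks, let $\cA$
be the event that all strands from marked sources end at marked sinks,
and that
\begin{equation}\label{dir2}
\sum_{\text{marked sources }e}f(e^+)^2\leq
\eta\sum_{e\text{ on other strands}}\big(f(e^+)-f(e^-)\big)^2
\end{equation}
for all functions $f$ on the vertices, with $f=0$ at missing ends. The
event in the proposition implies $\cA$, with $k=|A|$. Since $\cA$ depends
only on the strands, by Lemma~\ref{red-lem} it suffices to show that
$\cA$ has probability at most $\eta^{k/2}$ under a uniform loop-free
wiring of any such network. We use induction on $k$, the case $k=0$ being
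trivial.

Let $h(v)$ be the probability that the random walk from $v$ ends at a
marked sink. Set $h=1$ at the missing heads of marked sinks and $h=0$ at
all other missing ends. As $h(v)$ is the mean of $h(e^+)$ over the edges
leaving $v$, and as equally many edges enter $v$,
\[
\sum_{e:\,e^-=v}\big(h(e^+)-h(v)\big)^2
=\sum_{e:\,e^-=v}h(e^+)^2-\sum_{e:\,e^+=v}h(e^+)^2.
\]
Summing over $v$ and adding the terms from the sources gives
\[
\sum_e\big(h(e^+)-h(e^-)\big)^2=\sum_{\text{sinks }e}h(e^+)^2=k.
\]

We may assume that some wiring lies in $\cA$. For that wiring the `other
strands' contain no marked sink, so \eqref{dir2} with $f=h$ shows that
the sum of $h(e^+)^2$ over the marked sources is at most $\eta k$. This
conclusion does not refer to the wiring. Hence we can fix a marked source
$e$ with $h(e^+)\leq\sqrt\eta$. By Lemma~\ref{walk-lem}, its strand ends
at a marked sink with probability at most $\sqrt\eta$.

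Given such a strand, the remaining edges form a network with $k-1$ marked
sources and $k-1$ marked sinks, carrying a uniform loop-free wiring. The
event $\cA$ implies the corresponding event for that network, and the
induction hypothesis completes the proof.
\end{proof}

\section{Large cycles}\label{large-sect}

We first treat networks which contain a thickened copy of most of the
cubic lattice. We then show that the trajectories in~\eqref{fk} form such
a network.

\subsection{Networks with thick bonds}

Let $Q_r=\ZZ^3\cap[-r,r]^3$. A \emph{bond} is a nearest-neighbour pair in
$\ZZ^3$, and it is \emph{inner} if it meets $Q_r$. Let $\cG$ be a random
closed network on a fixed vertex set containing $Q_{r+1}$, and let $I$ be
a fixed set of vertices with $I\cap Q_{r+1}=Q_r$.

Suppose that a random set of inner bonds are declared \emph{thick}. Each
thick bond $xy$ comes with a vertex $m$, called its \emph{relay}, and two
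\emph{bundles}: a set of $K$ edges from $x$ to $m$, and a set of $K$ edges
from $y$ to $m$. All bundles are disjoint. Given all this, let the wiring
be uniform. Write $\varphi$ for the fraction of the edges leaving the
origin that are white, with $\varphi=0$ if there are no such edges.

\begin{proposition}\label{thick-prop}
For each $\eps>0$ there are $K$ and $\delta>0$, not depending on $r$, for
which the following holds. If
\begin{equation}\label{peierls}
\PP(\text{no bond of $F$ is thick})\leq\delta^{|F|}
\end{equation}
for all sets $F$ of inner bonds at mutual distance at least $9$, then
$\EE(\varphi)\leq\eps$.
\end{proposition}

To apply Proposition~\ref{white-prop} we must already know that the red
set conducts. We avoid the circularity by applying it only at places
where the red set fails \emph{next to} a region where it conducts. The
binary trees used to count such places are borrowed from
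Sznitman~\cite{sznitman} and R\'ath~\cite{rath}.

Call a bond \emph{open} if it is not inner, or if it is thick and each of
its bundles is at least half red. Regard an admissible $f$ as a function
on $\ZZ^3$ which vanishes outside $Q_r$. For $Q\subseteq\ZZ^3$ let
$\cE(Q)$ be the sum of $(f(x)-f(y))^2$ over the open bonds $xy$ in $Q$,
and write $\cE=\cE(\ZZ^3)$. Passing through the relays we see that
\begin{equation}\label{compare}
\cE\leq\frac4KD_R(f).
\end{equation}

Let $\ell=1000$ and $L_j=\ell^j$. A \emph{$j$-box} is a set
$L_jz+\{0,\dotsc,L_j-1\}^3$ with $z\in\ZZ^3$. Two $j$-boxes are
\emph{adjacent} if they share a face. We write $B^*$ for the block of
$3\times3\times3$ $j$-boxes centred at a $j$-box $B$, and a \emph{small
cube} is a block of $16\times16\times16$ $j$-boxes. We use the following
terms.
\begin{itemize}
\item A $0$-box, that is a site, is \emph{good} if its six bonds are
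open. A $(j+1)$-box $B$ is good if its bad $j$-boxes all lie in one small
cube. In that case fix such a cube inside $B$. The \emph{core} of $B$
consists of the $j$-boxes in $B$ that share none of their three
coordinates with a box of this cube.
\item A good $j$-box is \emph{linked} to a good $(j+1)$-box $B$ if a path
of good $j$-boxes in $B^*$ joins it to the core of $B$.
\item A good $j$-box $B_j$ is \emph{accessible} if there is an infinite
sequence $B_j,B_{j+1},\dotsc$ of good boxes, each linked to the next.
\item A \emph{$j$-defect} is a bad $j$-box adjacent to an accessible
$j$-box.
\end{itemize}
Call $X\subseteq\ZZ^3$ \emph{sparse} if, for every $j\geq0$, each subset
of $X$ of diameter at most $11L_j$ has at most $2^j$ points.

\begin{lemma}\label{sparse-lem}
There is an absolute constant $C_1$ such that the following holds. If $X$
is sparse and each site of $X$ is accessible or adjacent to an accessible
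site, then $\sum_{x\in X}f(x)^2\leq C_1\cE$ for all admissible $f$.
\end{lemma}

\begin{proof}
For a site $b$ let $f_b=f(b)$, and for a good $(j+1)$-box $B$ let $f_B$
be the mean of $f_b$ over the boxes $b$ in its core. We claim that for
adjacent good $j$-boxes,
\begin{equation}\label{poincare}
(f_B-f_{B'})^2\leq8^{-j}\cE(B\cup B').
\end{equation}
This is clear for $j=0$. Assume it for $j$, and let $B,B'$ be good
$(j+1)$-boxes, adjacent in the first direction say. Choose $b$ and $b'$
uniformly from the two cores, and choose $c$ uniformly among the second
coordinates occurring in both cores, all independently. Join $b$ to $b'$
by the four straight segments
\[
(b_1,b_2,b_3)\to(b_1,c,b_3)\to(b_1',c,b_3)\to(b_1',b_2',b_3)
\to(b_1',b_2',b_3').
\]
This path avoids both small cubes and has at most $5\ell$ steps. Each
random coordinate is uniform on at least $\ell/2$ values, so any given
step is used with probability at most $4/\ell^2$. A bond lies in the
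union of at most six pairs of adjacent $j$-boxes. By the Cauchy--Schwarz
inequality,
\[
(f_B-f_{B'})^2\leq5\ell\cdot4\ell^{-2}\cdot6\cdot8^{-j}\cE(B\cup B')
\leq8^{-j-1}\cE(B\cup B'),
\]
which proves~\eqref{poincare}.

If a $(j-1)$-box $b$ is linked to $B$, then it is joined to every box in
the core of $B$ by a self-avoiding path of at most $27\ell^3$ good boxes
in $B^*$. Hence
\begin{equation}\label{link}
(f_b-f_B)^2\leq162\ell^3\,8^{1-j}\cE(B^*).
\end{equation}

For $x\in X$ take a linked sequence $B_0(x),B_1(x),\dotsc$ in which
$B_0(x)$ equals $x$ or is adjacent to $x$. In the latter case the bond
between them is open. The site $B_0(x)$ is within distance
$L_1+\dotsb+L_j\leq2L_j$ of $B_j(x)$, so all of $B_j(x)^*$ is within
distance $5L_j$ of $x$. As $X$ is sparse, each bond lies in $B_j(x)^*$
for at most $2^j$ sites $x\in X$. Also $f_{B_j(x)}\to0$ as $j\to\infty$,
since $f$ has finite support. Telescoping, and using~\eqref{link} and
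Minkowski's inequality,
\[
\Big(\sum_{x\in X}f(x)^2\Big)^{1/2}\leq
\Big(1+\sum_{j\geq1}\big(162\ell^3\,8^{1-j}2^j\big)^{1/2}\Big)\cE^{1/2}.
\qedhere
\]
\end{proof}

\begin{lemma}\label{branch-lem}
If $B$ is a $(j+1)$-defect, then $B^*$ contains two $j$-defects that do
not lie in a common small cube.
\end{lemma}

\begin{proof}
Let $B'$ be an accessible box adjacent to $B$. Let $\cK$ be the set of
good $j$-boxes joined to the core of $B'$ by a path of good boxes in
$B\cup B'$. These are all accessible. So the set $\cD$ of bad $j$-boxes
in $B\cup B'$ adjacent to $\cK$ consists of defects.

Suppose that $\cD$ lies in a small cube. The complement of this cube in
$B\cup B'$ is connected and meets the core of $B'$. Following paths in
it, we find that all its boxes belong to $\cK$. Then $B$ is good, a
contradiction. Hence two boxes of $\cD$ differ by at least $16$ in some
coordinate.
\end{proof}

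\begin{proof}[Proof of Proposition~\ref{thick-prop}]
We first bound the probability that a given $n$-box is a defect. Repeated
use of Lemma~\ref{branch-lem} gives a binary tree of defects below it,
whose set $X$ of $2^n$ leaves consists of $0$-defects. There are at most
$\Gamma^{2^n}$ possible trees, where $\Gamma=(27\ell^3)^2$. The
descendants of a $j$-box are within distance $2L_j$ of it, and sibling
$j$-boxes are more than $15L_j$ apart. So leaves whose last common
ancestor has level $j+1$ are more than $11L_j$ apart. Thus $X$ is sparse.

Each $x\in X$ has a bond $xz$ which is not open, for one of three
reasons:
\begin{enumerate}
\item[(a)] the bond is inner and not thick;
\item[(b)] it is thick, and the bundle from $x$ is more than half white;
\item[(c)] it is thick, the bundle from $x$ is at least half red, and the
bundle from $z$ is more than half white.
\end{enumerate}
Fix the tree, and fix the bond and the reason for each leaf. Some set
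$X'$ of at least $2^n/3$ leaves share the same reason. In case (a) the
probability is at most $\delta^{|X'|}$, by~\eqref{peierls}.

Set $\eta=(8C_1+4)/K$. In case (b), Lemma~\ref{sparse-lem}
and~\eqref{compare} give
\[
\sum_{x\in X'}f(x)^2\leq\frac{4C_1}KD_R(f)\leq\eta D_R(f).
\]
In case (c), let $m_x$ be the relay of $xz$. Then $f(m_x)^2$ is at most
$2f(x)^2$ plus $4/K$ times the contribution to $D_R(f)$ of the bundle
from $x$. Hence $\sum_{x\in X'}f(m_x)^2\leq\eta D_R(f)$.

In both cases, condition on $\cG$ and the bundles. Form $A$ by picking
one edge uniformly from each of the $|X'|$ bundles specified to be mostly
white, independently of the wiring. On the event in question, $A$ is
entirely white with conditional probability at least $2^{-|X'|}$.
Moreover \eqref{dir} holds, with tails in case (b) and heads in case (c).
By Proposition~\ref{white-prop} the event has probability at most
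$(2\sqrt\eta)^{|X'|}$.

It follows that an $n$-box is a defect with probability at most
$p^{2^n}$, where
\[
p=18\,\Gamma\max\{\delta,2\sqrt\eta\}^{1/3}.
\]
We take $K$ large and $\delta$ small, so that $p\leq\frac12$.

Let $O_j$ be the $j$-box containing the origin. All bad sites lie in
$Q_{r+1}$, so for large $j$ all $j$-boxes are good, and hence accessible.
If $O_{j+1}$ is accessible and contains no $j$-defect, then by following
paths from its core we see that all its $j$-boxes are accessible.
Therefore the origin fails to be accessible with probability at most
$\ell^3\sum_{j\geq0}p^{2^j}\leq2\ell^3p$.

When the origin is accessible, $f(0)^2\leq\eta D_R(f)$ for all admissible
$f$. Applying Proposition~\ref{white-prop} to each single edge leaving
the origin, we conclude that $\EE(\varphi)\leq2\ell^3p+\sqrt\eta$. This
is at most $\eps$ for suitable $K$ and $\delta$.
\end{proof}

\subsection{The network of trajectories}

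In this subsection we assume that there is $\tau\in(0,\beta)$ with
\begin{equation}\label{window}
t\tau\leq\frac1{C_0},\qquad\frac{C_0}\nu\leq U\tau\leq\frac\nu{C_0},
\qquad(t\nu\tau)^2\geq C_0(1+U\tau),
\end{equation}
where $C_0>1$ is sufficiently large depending on $d$. Note that then
$\nu\geq C_0$, $t/U\leq\nu/C_0^2$ and $1/(\beta U)\leq\nu/C_0$.

Cut each trajectory at time $\tau$ into a \emph{first piece} and a
\emph{second piece}, and relabel the second pieces by an independent
uniform permutation. Let $\cG$ have vertices $(x,0)$ and $(x,\tau)$ for
$x\in\La$, and one edge for each piece. A first piece $\gamma$ leads from
$(\gamma(0),0)$ to $(\gamma(\tau),\tau)$, and a second piece leads from
$(\gamma(\tau),\tau)$ to $(\gamma(\beta),0)$. This is a closed network.
The way in which the pieces succeed one another is a wiring, whose loops
correspond to the cycles of $\pi$.

The interaction in~\eqref{fk} depends only on the pieces. So, given the
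labelled pieces, the wiring is uniform. The number of wirings is
$\prod_xn_x(0)!\,n_x(\tau)!$.

Let $c_x$ be the number of first pieces that are constant at $x$. Let
$b_{xy}$ be the number of first pieces with exactly one jump, from $x$ to
$y$. We need to show that these numbers are large, and we begin with a
moment bound.

\begin{lemma}\label{moment-lem}
Let $\tilde H$ be the Hamiltonian~\eqref{ham} on a subgraph of $\La$,
with an additional term $-\sum_yu_yn_y$ where $0\leq u_y\leq3t$. In its
Gibbs state, let $y$ be a site maximizing $\el n_y\er$. Then
$\el n_y\er\leq2\nu$ and $\el n_y^2\er\leq4\nu^2$.
\end{lemma}

\begin{proof}
Write $a=a_y$, $n=n_y$ and $m=\el n\er$. We use the energy--entropy
inequality of Roepstorff~\cite{roepstorff}, whose proof we recall. Let
$\tilde H$ have eigenvalues $E_i$ and Gibbs probabilities $p_i$, and let
$a_{ji}$ be the matrix elements of $a$ in an eigenbasis. The numbers
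$p_i|a_{ji}|^2/m$ sum to $1$. Under these weights $E_j-E_i$ has mean
$\el a^\dagger[\tilde H,a]\er/m$, while $\re^{-\beta(E_j-E_i)}$ has mean
$\el aa^\dagger\er/m=1+1/m$. By Jensen's inequality,
\[
-\beta\el a^\dagger[\tilde H,a]\er\leq m\log(1+1/m)\leq1.
\]
Now
\[
-a^\dagger[\tilde H,a]=Un(n-\tfrac12-\nu)-u_yn-t\sum_{z\sim y}a^\dagger a_z,
\]
and $|\el a^\dagger a_z\er|\leq m$ by the choice of $y$. Hence
\[
m^2\leq\el n^2\er\leq\Big(\nu+\frac12+(2d+3)\frac tU\Big)m+\frac1{\beta U}
\leq\frac32\nu m+\nu,
\]
and both claims follow.
\end{proof}

\begin{lemma}\label{stay-lem}
If the sites of $X\subseteq\La$ are at mutual distance at least $3$, then
\[
\PP(c_x<\nu/2\text{ for all }x\in X)\leq\re^{-\nu|X|/4}.
\]
\end{lemma}

\begin{proof}
Let $J_x$ be the number of jumps into or out of $x$ during $[0,\tau]$. A
first piece which visits $x$ and is not constant makes such a jump. Hence
\[
c_x\geq Y_x:=\frac1\tau\int_0^\tau n_x(s)\,ds-J_x.
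\]
Let $H'$ be obtained from $H$ by changing $t$ to $\re t$ on the edges at
$X$, and adding $\tau^{-1}\sum_{x\in X}n_x$. Let
$Z'=\tr(\re^{-\beta H'})$. By the Feynman--Kac formula and H\"older's
inequality for traces,
\begin{equation}\label{holder}
\EE\big(\re^{-\sum_{x\in X}Y_x}\big)
=\frac{\tr(\re^{-\tau H'}\re^{-(\beta-\tau)H})}Z
\leq\Big(\frac{Z'}Z\Big)^{\tau/\beta}.
\end{equation}

Let $H^\circ$ and $Z^\circ$ be the Hamiltonian and partition function on
$\La\setminus X$. Keeping only the terms of~\eqref{fk} without jumps at
$X$, we get $Z\geq Z^\circ\re^{-\beta U|X|/8}$.

In the other direction, $a_x^\dagger a_y+a_y^\dagger a_x\leq n_x+n_y$
gives
\[
H'\geq H^\circ-W+\sum_{x\in X}\big(V(n_x)+\lambda n_x\big),
\]
where $W=\re t\sum_{y\sim X}n_y$ and $\lambda=\tau^{-1}-2d\re t$. Note
that $0\leq\lambda\tau\leq1$. By convexity,
$\log\tr(\re^{-\beta(H^\circ-W)})-\log Z^\circ$ is at most $\beta$ times
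the expectation of $W$ in the Gibbs state of $H^\circ-W$. By
Lemma~\ref{moment-lem} that expectation is at most $4d\re t\nu|X|$.
Completing the square,
\[
\sum_{n\geq0}\re^{-\beta(V(n)+\lambda n)}\leq
\Big(1+\sqrt{\tfrac{2\pi}{\beta U}}\Big)
\re^{-\beta\lambda\nu+\beta\lambda^2/(2U)}.
\]
Collecting these bounds,
\[
\frac\tau{\beta|X|}\log\frac{Z'}Z\leq
-\nu+6d\re\,t\tau\nu+\frac{U\tau}8+\frac1{2U\tau}
+\sqrt{\frac{2\pi}{\beta U}}.
\]
By~\eqref{window} this is at most $-3\nu/4$ when $C_0$ is large. The
claim follows from~\eqref{holder} and Markov's inequality.
\end{proof}

\begin{lemma}\label{swap-lem}
Let $F$ be a set of vertex-disjoint edges of $\La$. The probability that
$c_x,c_y\geq\nu/2$ and $b_{xy},b_{yx}<K$ for all $xy\in F$ is at most
$(4K^2/C_0)^{|F|}$.
\end{lemma}

\begin{proof}
Take a configuration of labelled pieces in this event. For each
$xy\in F$, choose one constant first piece at $x$ and one at $y$. Replace
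the former by a piece jumping from $x$ to $y$ at time $s$, and the latter
by a piece jumping from $y$ to $x$ at time $s'$, where
$s,s'\in(0,\tau)$. The occupation numbers at times $0$ and $\tau$ do not
change, so neither does the number of wirings.

For $s<s'$ the interaction energy increases by
$U\int_s^{s'}(n_y-n_x+1)$. When the two times are interchanged it
increases by $U\int_s^{s'}(n_x-n_y+1)$. Since $\cosh\geq1$, integrating
over the two times multiplies the weight by at least
\[
t^2\int_0^\tau\!\!\int_0^\tau\re^{-U|s-s'|}\,ds\,ds'
=\frac{2t^2}{U^2}\big(U\tau-1+\re^{-U\tau}\big)
\geq\frac{t^2\tau^2}{1+U\tau}\geq\frac{C_0}{\nu^2}.
\]
The factors for different edges of $F$ multiply, as the edges are
vertex-disjoint.

There are at least $\nu^2/4$ choices of the two pieces for each edge. In
a resulting configuration $b_{xy},b_{yx}\leq K$, so it arises from at
most $K^{2|F|}$ choices. Thus $(C_0/4)^{|F|}$ times the probability of
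the event is at most $K^{2|F|}$.
\end{proof}

\subsection{Proof of Theorem~\ref{cycles-thm}}

We prove the following more precise statement.

\begin{proposition}\label{window-prop}
For $d\geq3$ and $\eps>0$ there is $C_0=C_0(d,\eps)$ such that
\eqref{long} holds whenever some $\tau\in(0,\beta)$
satisfies~\eqref{window}.
\end{proposition}

Theorem~\ref{cycles-thm} follows on taking $\tau=1/(U\sqrt\nu)$. For
fixed $t,U,\beta_0$ this is less than $\beta_0$ and
satisfies~\eqref{window} once $\nu$ is large.

\begin{proof}
Lemma~\ref{moment-lem} gives $\rho\leq2\nu$ and
$\EE(n_0(0)^2)\leq4\nu^2$. Lemma~\ref{stay-lem} with $X=\{0\}$ gives
$\rho\geq\EE(c_0)\geq\nu/4$.

Take $K$ and $\delta$ from Proposition~\ref{thick-prop}, with
$(\eps/8)^2$ in place of $\eps$. We may assume that $\delta<1$. Fix $r$
and let $L>4r+20$. Embed $Q_{r+1}$ in $\La$ using the first three
coordinates, and identify $x\in Q_{r+1}$ with the vertex $(x,0)$ of
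$\cG$. Let $I$ consist of the vertices $(x,0)$ and $(x,\tau)$ with $x$
within distance $r$ of the origin.

Declare an inner bond $xy$ thick if $c_x,c_y\geq\nu/2$ and
$\max\{b_{xy},b_{yx}\}\geq K$. Name its ends so that $b_{yx}\geq K$. Its
relay is then $(x,\tau)$, and its bundles consist of $K$ constant pieces
at $x$ and $K$ one-jump pieces from $y$ to $x$. If $C_0\geq12K$ there are
at least $6K$ constant pieces at $x$, so the bundles can be made
disjoint. We choose them by a fixed rule which does not look at the
wiring.

A bond which is not thick either has an end with $c_x<\nu/2$, or is as in
Lemma~\ref{swap-lem}. Summing over these three possibilities for each
bond, and using one of the two lemmas for at least half of the bonds, we
get for $F$ as in~\eqref{peierls} and $C_0$ large that
\[
\PP(\text{no bond of $F$ is thick})\leq
3^{|F|}\max\big\{\re^{-\nu/4},\,4K^2/C_0\big\}^{|F|/2}\leq\delta^{|F|}.
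\]
So $\EE(\varphi)\leq(\eps/8)^2$. As $0\leq\varphi\leq1$, the
Cauchy--Schwarz inequality bounds the expected number of white first
pieces starting at the origin by
\[
\EE\big(n_0(0)\varphi\big)\leq2\nu\cdot\eps/8\leq\eps\rho.
\]

If a first piece starting at the origin is red, then its cycle makes at
least $r$ jumps. The expected total number of jumps is
\[
t\,\partial_t\log Z=\beta t\sum_{xy\in E}
\el a_x^\dagger a_y+a_y^\dagger a_x\er\leq2d\beta t\rho|\La|.
\]
Hence the expected number of particles in cycles of length at most $k$
with at least $r$ jumps is at most $2d\beta t\rho|\La|k/r$. By
translation invariance,
\[
\rho-\rho_{>k}\leq\eps\rho+2d\beta t\rho k/r.
\]
Now let $L\to\infty$ and then $r\to\infty$.
\end{proof}

\section{Absence of condensation}\label{mott-sect}

The following holds in every dimension. Its proof is a contour argument
in space-time, in the spirit of~\cite{bku}.

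\begin{proposition}\label{decay-prop}
There is $C_2=C_2(d)$ such that \eqref{decay} holds whenever $\nu$ is a
positive integer, $\beta U\geq C_2$ and $t/U\leq(C_2\nu)^{-1}$.
\end{proposition}

\begin{proof}
Expanding in the occupation-number basis expresses $Z$ as an integral
over \emph{histories} $n(s)$, with $s$ in the circle of length $\beta$. A
jump from $z$ to a neighbour $z'$ has weight $t\sqrt{n_z(n_{z'}+1)}\,ds$,
evaluated just before the jump. There is also a factor
$\exp(-\sum_z\int V(n_z(s))\,ds)$. The trace
$\tr(a_x^\dagger a_y\re^{-\beta H})$ is the same integral over histories
having one additional jump, from $y$ to $x$ at time $0$, with weight
$\sqrt{n_y(n_x+1)}$. All weights are non-negative.

The closure of the set $\{(z,s):n_z(s)\neq\nu\}$ is a finite union of
arcs and circles, and it contains both ends of every jump. Group these
into \emph{clusters} by joining them along the ordinary jumps. Consider
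the cluster of $(x,0)$. The sum of $n_z(s)-\nu$ over this cluster is
unchanged by ordinary jumps and is periodic in $s$. So the cluster must
also contain $(y,0)$.

Split the history into two: one equal to $n$ on this cluster and to $\nu$
elsewhere, and one equal to $\nu$ on the cluster and to $n$ elsewhere.
The splitting is injective, and the weight factorizes because
$V(\nu)=0$. The second history contributes to $Z$. Therefore
$\el a_x^\dagger a_y\er$ is at most the total weight of the histories,
with the additional jump, that consist of a single cluster.

Choose $\kappa\geq16$ with $15(2d+2)^2\re^{-\kappa/4}\leq\frac1{20}$. If
$C_2\geq\kappa$ we can divide $[0,\beta]$ into $M$ slots of equal length
$\Delta$, with $\kappa\leq U\Delta\leq2\kappa$. Call a cell $(z,j)$
\emph{active} if $n_z\neq\nu$ at some time in the interior of slot $j$.
For a single cluster, the active cells form a connected subset $\cC$ of
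$\La\times\ZZ/M\ZZ$. This set contains $(x,1)$ or $(x,M)$, and has more
than $|x-y|$ elements.

Fix $\cC$ and let $A_j$ be the set of sites active in slot $j$. During
that slot, each site of $A_j$ either takes part in a jump or has
$\int V(n_z)\geq\kappa/2$. Hence
\[
1\leq\re^{-\kappa|A_j|/4}\cdot\re^{(\kappa/2)\#\{\text{jumps}\}}\cdot
\re^{\frac12\sum_z\int V(n_z)},
\]
where the jumps and integrals are those of slot $j$. We insert this for
each $j$ and then drop all restrictions inside $A_j$. The weight of the
histories with active set $\cC$ is thereby bounded by
\[
\re^{-\kappa|\cC|/4}\tr\big(a_x^\dagger a_yT_M\dotsm T_1\big),\qquad
T_j=\re^{-\Delta H_j}\otimes P_j.
\]
Here $H_j$ is the Hamiltonian on $A_j$ with potential $V/2$ and hopping
$t'=\re^{\kappa/2}t$, and $P_j$ projects on $n_z=\nu$ for all
$z\notin A_j$.

Let $N_j=\sum_{z\in A_j}n_z$, which commutes with $H_j$. We have
$H_j\geq\frac12\sum_{z\in A_j}V(n_z)-2dt'N_j$, and $2dt'\Delta\leq1/\nu$
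if $C_2$ is large. So
\[
\tr(T_j)\leq\tr\big(\re^{N_j/\nu}T_j\big)\leq
\Big(\sum_{n\geq0}\re^{-\kappa(n-\nu)^2/4+2n/\nu}\Big)^{|A_j|}
\leq15^{|A_j|},
\]
where we used $2n/\nu\leq2+2|n-\nu|$. On the range of $P_M$,
\[
\sqrt{n_y(n_x+1)}\leq N_M+2\nu+1\leq3\nu\,\re^{N_M/\nu},
\]
so $a_x^\dagger a_yT_M$ has trace norm at most $3\nu\cdot15^{|A_M|}$. The
trace of a product is bounded by the product of the trace norms. Thus the
weight belonging to $\cC$ is at most $3\nu(15\re^{-\kappa/4})^{|\cC|}$.

At most $(2d+2)^{2k}$ connected sets of $k$ cells contain a given cell.
It follows that
\[
\el a_x^\dagger a_y\er\leq6\nu\sum_{k>|x-y|}20^{-k}\leq\nu\,\re^{-|x-y|}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mott-thm}]
Take $C_0$ from Proposition~\ref{window-prop}, and let
$C=\max\{2C_0,C_2\}$. Proposition~\ref{decay-prop} gives~\eqref{decay}.

Set $\tau=\nu/(C_0U)$, which is less than $\beta$. Then
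$t\tau\leq1/(CC_0)$ and $C_0/\nu\leq U\tau=\nu/C_0$. Also
\[
(t\nu\tau)^2\geq C^2\nu/C_0^2\geq4\nu\geq C_0(1+U\tau).
\]
Thus \eqref{window} holds, and Proposition~\ref{window-prop}
gives~\eqref{long}.
\end{proof}

\begin{remark}
High density is used to make $K$ large, and our argument does not cover
small densities or the gas in the continuum. We have shown that the cycle
lengths diverge, not that they are of order $|\La|$. For fixed $t,U$ and
large $\nu$ one expects condensation in addition to infinite cycles, but
we do not prove this. Theorem~\ref{mott-thm} shows that it cannot be
inferred from the infinite cycles alone.
\end{remark}

\end{document}
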